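# The inhomogeneous kinetic wave equation for quadratic dispersive problems: derivation on the whole kinetic lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ampatzoglou, Collot and Germain derived a space-inhomogeneous three-wave kinetic equation from a quadratic Schrödinger model, for times smaller than the kinetic time by a power of the small parameter. We remove this loss, and reach every multiple of the kinetic time up to which the kinetic solution stays bounded. The result holds on $\mathbb R^d$, $d\ge3$, for compactly supported interaction symbols which vanish where the resonant manifolds degenerate. It includes the regime where transport and collisions balance. The proof rests on an operator norm bound for the flow linearized around the exact solution.

## 1. Introduction

Wave turbulence predicts that the local spectrum of a weakly nonlinear random wave field is transported at the group velocity and redistributed by resonant collisions. Collisions have an effect of order one only at the kinetic time, and the prediction should hold for as long as the kinetic equation can be solved. We prove this for the quadratic model of [ACG]. Randomness enters only through the data.

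### 1.1. The equation, the data, and the kinetic limit

We consider, on $\mathbb R^d$,
$$i\partial_tu=\epsilon^{-2}\omega(\epsilon D)u+\lambda M(Mu+M\bar u)^2,\qquad M=m(\epsilon D),\tag{1.1}$$
where $\omega(v)=\omega_0+|v|^2/2$, $\omega_0\in\{0,1\}$, and $m$ is smooth, real and even. The opposite sign of the linear term is obtained by replacing $u$ with $-\bar u$. The datum is the Gaussian field
$$u_0(x)=\int a(x,\xi)e^{i\xi\cdot x/\epsilon}\,dW(\xi),\qquad a\in C_c^\infty(\mathbb R^{2d}).\tag{1.2}$$
For an event $E$, the Wigner transform is
$$W_E^\epsilon[u](x,v)=(2\pi)^{-d}\,\mathbb E\Big[\mathbf 1_E\int\overline{u(x+\epsilon y/2)}\,u(x-\epsilon y/2)e^{iv\cdot y}dy\Big],$$
and $\widehat W$ denotes its Fourier transform in $x$.

The transport time is $\epsilon$ and the kinetic time is $T_{kin}=(\lambda\epsilon)^{-2}$. We take $T_{kin}=\epsilon^\gamma$ with $1\le\gamma<2$, and set $\beta=1$ if $\gamma=1$ and $\beta=0$ otherwise. In units of $T_{kin}$, the kinetic equation of [ACG] reads
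$$\partial_t\rho+\beta v\cdot\nabla_x\rho=\mathcal C[\rho],\qquad\rho(0)=|a|^2,\tag{KWE}$$
$$\mathcal C[\rho]=4\pi m^2\sum_{\sigma_1,\sigma_2=\pm}\int\delta(v-\sigma_1v_1-\sigma_2v_2)\,\delta(\Omega)\,m_1^2m_2^2\,(\rho_1\rho_2-\sigma_2\rho\rho_1-\sigma_1\rho\rho_2)\,dv_1dv_2 .$$
Here $\Omega=\omega(v)-\sigma_1\omega(v_1)-\sigma_2\omega(v_2)$, and an index $j$ means evaluation at $v_j$. The resonant manifolds are spheres and hyperplanes. They degenerate on the set
$$\mathcal Z=\{0\}\cup\{|v|^2=4\omega_0\}.$$

### 1.2. Background

*Derivation of the kinetic wave equation.* After the equilibrium result of Lukkarinen and Spohn [LS], Deng and Hani derived the homogeneous kinetic equation from the cubic Schrödinger equation, first for a short kinetic time [DH1] and then on its whole lifespan [DH2]. For three-wave interactions, Staffilani and Tran [ST] reached the kinetic time in the presence of noise. The deterministic results of Ma [Ma] and Brun [Br] stop before it.

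In the inhomogeneous setting, the theorem of [ACG] holds for $t\le\min(\epsilon,\epsilon^\nu T_{kin})$, with $\nu>0$. The kinetic time was reached for a stochastic lattice equation in [HRST], and for the Wick Schrödinger equation in [HSZ].

*Related methods.* Black, Drogin and Hernández [BDH] bound the Dyson series of a random Schrödinger equation by combining the noncommutative Khintchine inequality with a dyadic decomposition in time. This was applied to the Benjamin–Ono equation in [AHS], up to a logarithmic loss of the kinetic time. Section 8 starts from this idea.

The comparison with semicircular operators, and the use of noncommutativity to remove logarithms, come from random matrix theory [HT, Tr, BBH]. Estimating correlations by differentiating with respect to the random input goes back to [Ch, Du], among others. The closure in Section 6 is Kraichnan's [Kr].

### 1.3. Statement of the main result

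**Theorem 1.1.** *Let $d\ge3$ and $1\le\gamma<2$. Let $m\in C_c^\infty(\mathbb R^d)$ be real and even, and vanish on $\mathcal Z$. Suppose that (KWE) has a bounded continuous mild solution $\rho$ on $[0,\tau]$.*

*Then there is $\kappa>0$ such that, for small $\epsilon$, the problem (1.1)–(1.2) has a unique solution in $C([0,\tau T_{kin}];L^2)$ on an event $E$ of probability at least $1-\exp(-\epsilon^{-\kappa})$. Moreover,*
$$\sup_{0\le t\le\tau}\ \sup_{\xi}\int\big|\widehat W_E^\epsilon[u(tT_{kin})](\xi,v)-\widehat\rho(t,\xi,v)\big|\,dv\le\epsilon^\kappa .$$

**Remark 1.2.** No smallness of $a$ or $\tau$ is assumed. For $\omega_0=0$, the vanishing condition is the hypothesis $m(0)=0$ of [ACG].

**Remark 1.3.** The theorem does not cover every model in [ACG]. There, $m$ is only bounded, and need not vanish anywhere when $\omega_0=1$. We do not reach the kinetic time in that generality, nor for $d=2$. The error bound of [ACG] is also finer at very short times.

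### 1.4. Strategy of the proof

We run a continuity argument on the propagator $U$ of the equation linearized around the exact solution.

First, a subpolynomial bound on $U$ implies the kinetic equation (Sections 4–6). Gaussian integration by parts gives exact formulas for the covariance and for $\mathbb EU$. The expectations in these formulas factorize, because a certain operator acting on matrices is compact (Lemma 2.1(d)). The resulting closed system is stable around the kinetic solution.

Second, the kinetic equation gives back a better bound on $U$ (Sections 7–8). A direct use of Khintchine's inequality would lose the exponential of the assumed bound, and the exponential of a logarithm. We avoid the first loss by showing that $U$ is of size $O(1)$, up to a part which hardly affects the potential. We reduce the second to an iterated logarithm.

## 2. Notations

### 2.1. The periodic problem

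Rescale space by $\epsilon$ and time by $T_{kin}$, and put $T=T_{kin}/\epsilon^2\to\infty$. Then
$$i\partial_tu=T\omega(D)u+\sqrt T\,M(Mu+M\bar u)^2,\qquad M=m(D),\quad0\le t\le\tau.\tag{2.1}$$
Except in Section 3.2, we work on a torus of side $bT$. The symbol $a$ is then $b$-periodic in $x$, and $\rho$ is a bounded periodic solution of (KWE) with $\beta=1$. Choose $R_0$ so that $m$ and $a$ vanish for $|v|\ge R_0/2$, and take $b\gg(1+\tau)R_0$.

Constants depend only on these parameters, on $m$, on $\|\rho\|_\infty$, and on finitely many derivatives of $a$. We set
$$L=\log T,\qquad\ell=\log L,\qquad K=\exp(L^{1/10}),\qquad h=L^{-20}.$$
An event is *rare* if its probability is at most $\exp(-T^c)$.

Let $H$ be the space of complex functions $f=\sum_{|k|\le R_0}\hat f(k)e^{ik\cdot x}$, with the real scalar product $2\operatorname{Re}\int f\overline{f'}$. Its dimension is $\mathcal N\simeq T^d$. Real-linear objects are extended to the complexification of $H$, and $\top$ denotes transposition. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\mathfrak S^p}$ for the Schatten norms, and
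$$\|X\|_p=\mathcal N^{-1/p}\|X\|_{\mathfrak S^p}.$$
Let $\mathrm{Op}(f)$ be the operator $f(x/T,D)$, followed by the projection on $H$.

Set $z=e^{iTt\omega(D)}u$ and $\iota_tf=2\operatorname{Re}Me^{-iTt\omega(D)}f$, and let $J$ be multiplication by $-i$. Define symmetric operators $B_t(f)$ by
$$\langle B_t(f)f',f''\rangle=\sqrt T\int\iota_tf\,\iota_tf'\,\iota_tf''\,dx .$$
The periodic problem is
$$\partial_tz=JB_t(z)z,\qquad z(0)=Ag,\qquad A=(2\pi)^{d/2}\mathrm{Op}(a),\tag{2.2}$$
where $g$ is a standard Gaussian vector in $H$. Independent copies are denoted $g',g''$, and $\nabla$ is the derivative in $g$.

Put $V_t(f)=2JB_t(f)$. For $\zeta\in\mathbb C$, let $U^\zeta(t,s)$ be the propagator generated by $\zeta V_t(z(t))$, and let $U=U^1$. Then
$$\nabla z(t)=U(t,0)A,\qquad z(t)=U^{1/2}(t,0)z(0),\qquad(U^\zeta)^{-1}=J^\top(U^\zeta)^\top J.\tag{2.3}$$

### 2.2. The interaction vertex

We also view $B_t$ as a map $H\otimes H\to H$, and identify $H\otimes H$ with the Hilbert–Schmidt operators. With $(e_i)$ an orthonormal basis, set
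$$\mathcal S_{t,r}(X,Y)=B_t(X\otimes Y)B_r^\top=\sum_{i,j}X_{ij}B_t(e_i)YB_r(e_j).$$
This is symmetric in $X$ and $Y$. An index $\psi$ in place of a time means integration against $\psi$; for instance $B_\psi=\int\psi(t)B_t\,dt$.

**Lemma 2.1.** *There are $c_0>0$, $\theta<1$ and an even $p_0\ge2d$ with the following properties. Let $|\psi|,|\psi'|\le1$ be supported in an interval $I\subset[0,\tau]$, and let $\mathcal S=\mathcal S_{\psi,\psi'}$.*

(a) $\int_0^\tau\|B_t\Psi\|^2dt\lesssim\|\Psi\|^2$ *for* $\Psi\in H\otimes H$. *In particular* $\|B_\psi\|\lesssim\|\psi\|_{L^2}$.

(b) $\|\mathcal S(X,Y)\|_r\lesssim|I|\,\|X\|_p\|Y\|_q$ *if* $1/r=1/p+1/q\le1$.

(c) $\|\mathcal S(X,Y)\|_p\lesssim|I|^{1-2/p}\|X\|\,\|Y\|_{\theta p}$, *uniformly in* $p\ge2$.

(d) *As an operator on $H\otimes H$, $\mathcal S(X,\cdot)$ has $\mathfrak S^{p_0}$ norm $\lesssim\|X\|$. The operator $\iint k(t,r)\mathcal S_{t,r}(J,\cdot)\,dt\,dr$ has $\mathfrak S^{p_0}$ norm $\lesssim\|k\|_\infty$.*

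(e) $\|B_\psi(f)\|\lesssim T^{-c_0}\|f\|$, *and* $\|\mathcal S(X,Y)\|_q\lesssim T^{-2c_0/p}\|X\|_{\mathfrak S^p}\|Y\|_q$.

(f) $\|X\mathcal S(\Psi,Y)\|_2\lesssim\|X\|_{p_0}\|Y\|_{p_0}\|\Psi\|_2$.

The proof is in Appendix A.

### 2.3. Norms in time

A quantity is *negligible* if it is $O(T^{-N})$, where the fixed number $N$ can be taken as large as we wish. Negligible terms will be omitted.

Let $F$ be a function of one or two time variables, with values in a normed space. We set
$$\|F\|_*=\sup_\nu\Big\|\int e^{i\nu\cdot t}F(t)\,dt\Big\| .$$
We write $\|F\|_{\mathcal A}\le\alpha$ if $F=\sum_jF_je^{i\nu_j\cdot t}$ with $\sum\|F_j\|\le\alpha$, up to an error which is polynomially bounded and negligible in $L^1$. If $F$ has a polynomial Lipschitz constant, averaging over small cubes makes the error uniformly negligible. For random $F$, the $\nu_j$ are deterministic and the $F_j$ are measured in a norm on random variables. An additional index $q$ means that operators are measured in $\|\cdot\|_q$.

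Cutting its Fourier series at a high power of $T$ shows that a step function has $\mathcal A$ norm $\lesssim L$. Therefore
$$\|FF'\|_{\mathcal A}\le\|F\|_{\mathcal A}\|F'\|_{\mathcal A},\qquad\|FF'\|_*\le\|F\|_*\|F'\|_{\mathcal A},\qquad\Big\|\int^tF\Big\|_{\mathcal A}\lesssim L\|F\|_*.\tag{2.4}$$
In our Dyson series, the Fourier transform of the potential is $O(T^C/\langle\nu\rangle)$. The frequencies discarded in the last rule then have negligible $\ell^1$ norm, so this rule can be iterated.

For kernels $F(t,s)$, juxtaposition means composition as integral operators in time, and
$$\|PFP'\|_{\mathcal A}\le\|P\|_{\mathcal A}\|F\|_*\|P'\|_{\mathcal A}.$$
We write $\mathcal S(F,F')$ for the kernel $\mathcal S_{t,r}(F(t,r),F'(t,r))$, and $F^\top$ for the kernel $F(s,t)^\top$.

### 2.4. The kinetic kernels

To two kernels $Q,R$ we associate
$$\Sigma=4J\,\mathcal S(Q,RJ),\qquad\Pi=2J\,\mathcal S(Q,Q)J^\top.\tag{2.5}$$
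Let $\mathbf Q_0=\delta(t)AA^\top\delta(s)$. Let $\Delta(t)=T\langle Tt\rangle^{-3/2}$, so that $\|\Delta\|_{L^1}\lesssim1$.

**Lemma 2.2.** *There are deterministic kernels $Q_*,R_*$, with $R_*=0$ for $t<s$ and*
$$Q_*(t,t)=(2\pi)^d\mathrm{Op}\big(\rho(t,x+tv,v)\big),$$
*which have the following properties.*

(i) *If each of $P,P'$ is $1$, $J$, or a value of $Q_*$ or $R_*J$, then*
$$\|\mathcal S_{t,r}(P,P')\|\lesssim\Delta(t-r),\qquad\|\mathcal S_{t,r}(P,Y)\|_2\lesssim\Delta(t-r)\|Y\|_2 .$$

(ii) *Define $\Sigma_*,\Pi_*$ from $Q_*,R_*$ by (2.5). Let $\tilde R$ be the retarded inverse of $\partial_t-\Sigma_*$, and let $\tilde Q=\tilde R(\mathbf Q_0+\Pi_*)\tilde R^\top$. Then $Q_*,R_*,\tilde Q,\tilde R$ are bounded and have $\mathcal A$ norms $\lesssim L^2$. The differences $X=\tilde Q-Q_*$ and $X=\tilde R-R_*$ satisfy*
$$\sup\|X\|\le T^{-c},\qquad\|\mathcal S(X,Y)\|_*+\|\mathcal S(XJ,Y)\|_*\le T^{-c}\|Y\|_{\mathcal A}.$$

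The proof is in Appendix B.

### 2.5. Gaussian inequalities

We use the following standard facts. For smooth $F$ with values in a normed space and $n\ge1$, Pisier's inequality [Pi] is
$$\mathbb E\|F-\mathbb EF\|^n\le(\pi/2)^n\,\mathbb E\|\nabla F(g)[g']\|^n.\tag{2.6}$$
For linear $\Psi$ and deterministic $Y$, the contraction principle gives
$$\mathbb E\|\Psi(Yg')\|\lesssim\|Y\|\,\mathbb E\|\Psi(g')\|.\tag{2.7}$$
For $p\ge2$, the noncommutative Khintchine inequality [LP] is
$$\Big(\mathbb E\Big\|\sum g_iX_i\Big\|_p^p\Big)^{2/p}\lesssim p\Big\|\sum X_iX_i^*\Big\|_{p/2}+p\Big\|\sum X_i^*X_i\Big\|_{p/2}.\tag{2.8}$$
Taking $p=L$ gives a bound in operator norm, with a loss $\sqrt L$.

Iterating (2.8) bounds $\sum g_ig_j'X_{ij}$ in $L^p(\mathfrak S^p)$ by $Cp$ times the largest $\mathfrak S^p$ norm of its four *flattenings* [HP]. These are the matrices obtained by attaching each of $i,j$ to the row index or to the column index.

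For scalar functions, the covariance and the third cumulant are given by the tree formula [BK]:
$$\operatorname{Cov}(F_1,F_2)=\int_0^1\mathbb E\langle\nabla F_1(g_1),\nabla F_2(g_2)\rangle\,d\alpha_2,\tag{2.9}$$
$$\kappa_3(F_1,F_2,F_3)=\sum_{\rm cyclic}\int_{[0,1]^2}\mathbb E\,\nabla^2F_1(g_1)[\nabla F_2(g_2),\nabla F_3(g_3)]\,d\alpha_2d\alpha_3.\tag{2.10}$$
Here the $g_j$ are standard Gaussian vectors, $g_1$ and $g_j$ have correlation $\alpha_j$, and $g_2,g_3$ have correlation $\min(\alpha_2,\alpha_3)$.

Finally, the $r$-neighbourhood of a set of Gaussian measure at least $1/2$ has measure at least $1-e^{-r^2/2}$ [Bo].

## 3. Proof of Theorem 1.1

### 3.1. The continuity argument

Fix $t_*\le\tau$. For $1\le j\le5$, let $\mathcal G_j$ be the set of $g$ such that $\|g\|\le jT^d$, the solution exists on $[0,t_*]$, and
$$\Big\|\int_Ie^{i\nu t}V_t(z(t))\,dt\Big\|\le jL^2h^{1/2},\qquad\|U^\zeta(t,s)\|\le jK.\tag{3.1}$$
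These bounds are required for all intervals $I$ with $|I|\le h$, all $\nu\in\mathbb R$, all $|\zeta|\le2$ and all $s\le t\le t_*$.

We show in Section 4 that if $\mathbb P(\mathcal G_2)\ge1/2$, then the complement of $\mathcal G_3$ is rare. Expectations are then taken with a smooth cutoff, equal to one on $\mathcal G_3$. Define
$$\mu(t)=\mathbb Ez(t),\qquad Q(t,s)=\operatorname{Cov}(z(t),z(s)),\qquad R(t,s)=\mathbf 1_{t>s}\mathbb EU(t,s).$$
Define $\Sigma,\Pi$ by (2.5), and set on $[0,t_*]^2$
$$x_q=\|\Sigma-\Sigma_*\|_{*,q}+\|\Pi-\Pi_*\|_{*,q}.$$
Let $n_0=d+3$, and let $p$ be the large constant fixed in Section 6. For $j=1,2$, the statement $\mathcal H_j(t_*)$ consists of three bounds:

- (H1) $\mathbb P(\mathcal G_j)\ge1/2$;
- (H2) $\sum_k\langle Tk\rangle^{n_0}|\hat\mu(t,k)|\le j/T$ for $t\le t_*$;
- (H3) $x_p\le j\,\mathcal N^{-1/p}T^{c_0/2p}$.

Propositions 5.1, 6.1 and 8.1 show that $\mathcal H_2(t_*)$ implies $\mathcal H_1(t_*)$, for large $T$ and uniformly in $t_*$.

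By (2.3), $z$ is polynomially bounded on $\mathcal G_5$. Hence $\mathcal G_1(t_*)\subset\mathcal G_2(t_*+T^{-N})$ for large $N$. The quantities in (H2) and (H3) change negligibly in such a step. So $\mathcal H_1(t_*)$ implies $\mathcal H_2(t_*+T^{-N})$. Since $\mathcal H_2(0)$ holds, so does $\mathcal H_1(\tau)$.

Each value $\iota_tz(t)(x)$ has gradient $O(K)$ and small mean. Gaussian concentration therefore gives, outside a rare event,
$$\|U\|\le3K,\qquad\|\iota_tz(t)\|_{L^\infty}\le T^{1/8}.\tag{3.2}$$
Proposition 6.1 also gives
$$\sup_t\|Q(t,t)-Q_*(t,t)\|_1\le T^{-c}.\tag{3.3}$$

### 3.2. Return to the whole space

Let $\beta_\epsilon=T_{kin}/\epsilon$. The rescaled datum is $(2\pi)^{d/2}a(\beta_\epsilon x/T,D)g$, where $g$ is a complex white noise on $\mathbb R^d$.

To each $x_0\in T\mathbb Z^d$ within distance $bT/8$ of the support of the datum, attach a periodic problem with the same symbol and the same noise on the ball $|x-x_0|\le bT/16$. To the other $x_0$, attach the zero solution.

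- If $\gamma=1$, periodize $a$. For large $b$, the periodic kinetic solution is the periodization of $\rho$.
- If $\gamma>1$, use the symbol $a(\beta_\epsilon x_0/T+\beta_\epsilon\varphi((x-x_0)/T),v)$, where $\varphi$ is smooth, periodic, and equal to the identity on $|x|\le b/4$. By Gronwall's lemma, the periodic kinetic solution stays within $O(\beta_\epsilon)$ of $\rho(t,\beta_\epsilon x_0/T,v)$ on $[0,\tau]$.

There are polynomially many periodic problems, so (3.2) holds for all of them outside a rare event.

Replace $\omega$ by a function in $C_c^\infty$ which equals $\omega$ for $|k|\le R_0$. This affects only modes which do not interact and are negligibly excited. Then cut the kernels of $\omega(D)$, of $M$ and of the operator defining the datum at distance $T^{1/10}$. We call the result the truncated problem. The changes are negligible, so Duhamel's formula shows that (3.2) persists, with doubled constants, for the truncated periodic problems.

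Consider two truncated solutions with $|Mu|\le T^{1/4}$, and let $f$ be their difference. An energy estimate gives
$$\big\|e^{-T^{-1/10}|x-x_0|}f(t)\big\|_{L^2}\le e^{CT^{9/10}t}\big\|e^{-T^{-1/10}|x-x_0|}f(0)\big\|_{L^2}.$$
The same estimate holds for the linearized equation.

Take $b$ large. By continuity in time, the truncated solution on $\mathbb R^d$ exists on $[0,\tau]$, and on each ball $|x-x_0|\le bT/32$ it is within $e^{-cbT^{9/10}}$ of the attached solution. Under its linearized flow, data supported in a cube of side $T$ stay within distance $O(T)$ of that cube and evolve as on the torus, up to exponentially small errors. Summing over cubes, this flow is $O(K)$ on $L^2(\mathbb R^d)$.

A last use of Duhamel's formula shows that, outside a rare event, the true solution exists and is negligibly close to the truncated one. This defines $E$. Uniqueness holds because the nonlinearity is locally Lipschitz on $L^2$.

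Now cut the covariance operator of $u(t)$ into blocks, according to cubes of side $T$. Distant blocks are negligible, since up to negligible errors they involve independent parts of the noise. There remain $O((\epsilon T)^{-d})$ blocks near the support of the datum.

By (3.3), each of them differs by $O(T^{d-c})$ in trace norm from the corresponding block of $(2\pi)^d\rho(t,\beta_\epsilon x/T,D)$. Here we mollify $\rho$ in $v$ at scale $T^{-1/2}$, which makes this operator local and costs $O(T^{-1/2})$. By (H2), the mean contributes $O(\epsilon^{-d}T^{-2})$ in trace norm. The total error is thus $O(\epsilon^{-d}T^{-c})$.

Finally, an operator $\Gamma$ with Fourier kernel $\hat\Gamma$ satisfies $\int|\hat\Gamma(v+\eta,v-\eta)|\,dv\le\|\Gamma\|_{\mathfrak S^1}$. Undoing the scaling proves the theorem. ∎

## 4. Factorization of expectations

In Sections 4–8 we assume $\mathcal H_2(t_*)$, and all times lie in $[0,t_*]$. Unless stated otherwise, norms of random quantities are suprema over $\mathcal G_5$.

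**Definition 4.1.** A random operator $w$ is *tame* if
$$\nabla w[e]=\sum_\alpha X_\alpha B_{\psi_\alpha}(Y_\alpha e)Z_\alpha\tag{4.1}$$
with deterministic $|\psi_\alpha|\le1$. We set $[w]=\|w\|+\inf\sum\|X_\alpha\|\|Y_\alpha\|\|Z_\alpha\|$.

The norm $[\,\cdot\,]$ is submultiplicative. By Lemma 2.1(e),
$$\|\nabla w[e]\|\lesssim T^{-c_0}[w]\,\|e\|.$$
We call *letters* the operators $S_\psi=\int\psi(t)B_t(z(t))\,dt$, where $\psi=\mathbf 1_Ie^{i\nu t}$.

**Lemma 4.2.** *Let $|\zeta|\le2$. On $I=[s,s+h]$,*
$$\|U^\zeta(\cdot,s)-1\|_{\mathcal A}\lesssim L^3h^{1/2}.\tag{4.2}$$
*The letters and the values $U^\zeta(t,s)$ are tame, with norms at most $K^C$. As a function of its times with values in the tame operators, $U^\zeta$ has $\mathcal A$ norm at most $K^C$.*

*Proof.* By (2.4) and (3.1), the term of order $n$ in the Dyson series on $I$ has $\mathcal A$ norm at most $(CL^3h^{1/2})^n$. This gives (4.2). With $s_j=jh$, write
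$$U^\zeta(t,0)=\sum_j\mathbf 1_{[s_j,s_{j+1}]}(t)\,U^\zeta(t,s_j)U^\zeta(s_j,0).$$
Together with the formula for the inverse in (2.3), this gives $\|U^\zeta\|_{\mathcal A}\le K^C$ in operator norm. Next,
$$\nabla S_\psi[e]=\int\psi B_t(U(t,0)Ae)\,dt,\qquad\nabla U^\zeta(t,s)[e]=\zeta\int_s^tU^\zeta(t,r)V_r(U(r,0)Ae)U^\zeta(r,s)\,dr.$$
Expanding the propagators in exponentials puts both expressions in the form (4.1). Finally, the coefficients of the Dyson series on $I$ are products of letters and of $J$. Differentiating a product of $n$ letters costs a factor $nK^C$, so the series also converges in the tame norm. ∎

**The cutoff.** Along a segment of length $T^{c_0/2}$ in $\mathcal G_5$, the quantities in (3.1) vary by at most $T^{-c_0/2}K^C$. By continuity, the $T^{c_0/2}$-neighbourhood of $\mathcal G_j$ lies in $\mathcal G_{j+1}$ for $j\le4$. By (H1), the complement of $\mathcal G_3$ is therefore rare.

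Mollifying the indicator of a neighbourhood of $\mathcal G_3$ gives a smooth function $\chi$, equal to one on $\mathcal G_3$ and supported in $\mathcal G_4$, with polynomially bounded derivatives. In all expectations, every function of $g$ is multiplied by $\chi(g)$. Terms in which $\chi$ is differentiated are supported on a rare event, and are negligible.

The same neighbourhood argument gives a concentration bound. If $F\ge0$ has gradient at most $T^{-c_0}K^C$ on $\mathcal G_5$, then
$$F\le3\,\mathbb EF+T^{-c_0/4}\quad\text{outside a rare event.}\tag{4.3}$$

**Triangles.** Consider the tensor
$$\big\langle f_1,\mathcal S_{\psi,\psi'}(XB_{\psi''}(f_2)Z,\,Y)f_3\big\rangle=\operatorname{tr}\big(B_\psi(f_1)XB_{\psi''}(f_2)ZB_{\psi'}(f_3)Y^\top\big).$$
As a map from $(f_2,f_3)$ to $f_1$, it is
$$\mathcal T:\ \Psi\longmapsto B_\psi\big(X\,\mathcal S_{\psi'',\psi'}(\Psi,Z)\,Y^\top\big).$$
Lemma 2.1(a), (d) and (f) give
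$$\|\mathcal T\|_{\mathfrak S^{p_0}}\lesssim\|X\|\|Y\|\|Z\|,\qquad\text{and}\qquad\|\mathcal T\|\lesssim\|X\|_{p_0}\|Z\|_{p_0}\ \text{ if }Y=1.\tag{4.4}$$
The same bounds hold with $f_1$ and $f_3$ exchanged.

**Lemma 4.3.** *Let $w_1,w_2,w_3$ be tame functions of at most three copies of $g$, and let $\mathcal S=\mathcal S_{\psi,\psi'}$. Then*
$$\big\|\mathbb E[\mathcal S(w_1,w_2)w_3]-\mathcal S(\mathbb Ew_1,\mathbb Ew_2)\,\mathbb Ew_3\big\|_{\mathfrak S^{p_0}}\lesssim[w_1][w_2][w_3].$$

*Proof.* Apply (2.9) to the covariance of $\mathcal S(w_1,w_2)$ and $w_3$, and insert (4.1). Each term has the form
$$\mathcal T\,(YY'^\top\otimes X')\,B^\top_{\psi}Z',$$
and is bounded by (4.4).

Then apply (2.9) to $\mathbb E\mathcal S(w_1,w_2)-\mathcal S(\mathbb Ew_1,\mathbb Ew_2)$. Each term has the form
$$B_\psi(X\otimes X')\,\mathcal R\,(Z\otimes Z')B_{\psi'}^\top,\qquad\mathcal R=\sum_{i,j}(YY'^\top)_{ij}B_{\psi_1}(e_i)\otimes B_{\psi_2}(e_j).$$
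The operator $\mathcal R$ is $\mathcal S_{\psi_1,\psi_2}(YY'^\top,\cdot)$, so Lemma 2.1(d) applies. ∎

## 5. Control of the mean

**Proposition 5.1.** *(H2) holds with $j=1$.*

*Proof.* Let $z^y$ be the solution with $a$ translated by $y$ in the first coordinate, and let $z_j=\partial_y^jz^y|_{y=0}$. The equation and the law of $g$ are invariant under translations. Hence
$$\mathbb Ez_j=(T\partial_{x_1})^j\mu,\qquad\mathbb E\,\partial_y^j(\iota_tz^y)^2\big|_{y=0}=(T\partial_{x_1})^j\,\mathbb E(\iota_tz)^2.\tag{5.1}$$

In this proof, random quantities are measured in $L^n(\mathbb P)$. Each bound is claimed for every fixed $n$, so Hölder's inequality may be used freely. We show by induction that
$$\|z_j\|_{\mathcal A}\le T^{o(1)}\sqrt{\mathcal N}\quad(j\le2n_0),\qquad\|V(z_j)\|_*+\|\nabla z_j\|_{\mathcal A}\le T^{o(1)}\quad(j\le n_0).\tag{5.2}$$
The case $j=0$ follows from (2.3) and Lemma 4.2. For $j\ge1$,
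$$\partial_tz_j=V_t(z)z_j+\tfrac12\sum_{0<i<j}\tbinom jiV_t(z_i)z_{j-i}.$$
Since $V_t(f)f'=V_t(f')f$, we may put the smaller index inside $V$. Duhamel's formula and (2.4) then give the first bound in (5.2).

Let now $j\le n_0$ and $v_q=\|V(z_j)\|_{*,q}$. Lemma 2.1(a) gives $v_2\le T^{o(1)}$. Differentiate the equation for $z_j$ in $g$. The only source term not covered by the induction is $V(z_j)\nabla z$, so
$$\|\nabla z_j\|_{\mathcal A,q}\le T^{o(1)}(1+v_q).$$
By (5.1) and (H2), $\|V_t(\mathbb Ez_j)\|\lesssim T^{-1/2}$. For the fluctuation we use (2.6) and (2.8). For an operator $Y$, the variance of $B_\psi(Yg')$ is $\mathcal S_{\psi,\bar\psi}(YY^*,1)$, and by Lemma 2.1(c) its norm in $\|\cdot\|_{q/2}$ is $\lesssim\|Y\|_{\theta q}^2$. Thus, for large fixed $q$,
$$v_q\le T^{o(1)}(1+v_{\theta q}).$$
Interpolating $v_{\theta q}$ between $v_2$ and $v_q$ gives $v_q\le T^{o(1)}$. Since $v_\infty\le\mathcal N^{1/q}v_q$ and $q$ is arbitrary, (5.2) follows.

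By (5.1), (5.2) and the same argument in the other coordinates, the Fourier coefficients of $\mathbb E(\iota_tz)^2$ are at most $T^{o(1)}\langle Tk\rangle^{-2n_0}$. Since $m$ is even and $m(0)=0$, we have $|m(k)|\lesssim|k|^2$. Taking the expectation in (2.2) gives
$$|\hat\mu(t,k)|\le T^{-3/2+o(1)}\langle Tk\rangle^{2-2n_0}.$$
Summing in $k$ proves the claim. ∎

## 6. Comparison to the kinetic wave equation

**Proposition 6.1.** *If $p$ is large enough, (H3) holds with $j=1$, and $\sup\|Q-Q_*\|_2\le T^{-c}$. Moreover, for $Y\in\{1,J\}$ and every $s$,*
$$\|\mathcal S(Q-Q_*,Y)\|_*+\|\mathcal S(Q(s,s)-Q_*(s,s),Y)\|_*\le T^{-c}.\tag{6.1}$$

*Proof.* **Step 1.** *The closed equations.* Let $z^{(j)}$ be the solution built from $g_j$ in (2.9)–(2.10), with $z=z^{(1)}$. Set $\Gamma_j(t,r)=\nabla z^{(j)}(t)\nabla z(r)^\top$. Then $\int_0^1\mathbb E\Gamma_j\,d\alpha_j=Q$. Formula (2.9) gives, for $t>s$,
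$$\partial_tR=V_t(\mu)R+4\int d\alpha_2\int_s^t\mathbb E\big[J\mathcal S_{t,r}(\Gamma_2(t,r),U(t,r)J)\,U(r,s)\big]dr.$$
We also have
$$\nabla^2z(t)[e,e']=\int_0^tU(t,r)V_r(\nabla z(r)e)\,\nabla z(r)e'\,dr.$$
Inserting this in (2.10) gives
$$\begin{aligned}\partial_tQ=V_t(\mu)Q&+4\iint d\alpha\int_0^t\mathbb E\big[J\mathcal S_{t,r}(\Gamma_2(t,r),U(t,r)J)\,\Gamma_3(s,r)^\top\big]dr\\&+2\iint d\alpha\int_0^s\mathbb E\big[J\mathcal S_{t,r}(\Gamma_2(t,r),\Gamma_3(t,r))\,J^\top U(s,r)^\top\big]dr.\end{aligned}$$
Finally, $Q(0,s)=AA^\top R(s,0)^\top$.

Expand the propagators and the step functions in exponentials, using Lemma 4.2. Apply Lemma 4.3 to each term, and recall that $\|V_t(\mu)\|\lesssim T^{-1/2}$. We obtain
$$\partial_tR=\delta(t-s)+\Sigma R+\mathcal E_1,\qquad\partial_tQ=\Sigma Q+\Pi R^\top+\mathcal E_2,$$
where $\tilde R\mathcal E_j$ has $\mathcal A$ norm at most $K^C$ with values in $\mathfrak S^{p_0}$.

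**Step 2.** *The differences.* Put $\delta R=R-\tilde R$, $\delta Q=Q-\tilde Q$, $\delta\Sigma=\Sigma-\Sigma_*$ and $\delta\Pi=\Pi-\Pi_*$. Then
$$\begin{aligned}\delta R&=\tilde R\,\delta\Sigma\,R+\tilde R\mathcal E_1,\\ \delta Q&=\tilde R(\mathbf Q_0+\Pi_*)\,\delta R^\top+\tilde R\,\delta\Sigma\,Q+\tilde R\,\delta\Pi\,R^\top+\tilde R\mathcal E_2.\end{aligned}\tag{6.2}$$
Hence $y_q=\|\delta R\|_{\mathcal A,q}+\|\delta Q\|_{\mathcal A,q}$ satisfies
$$y_q\le K^C\big(x_q+\mathcal N^{-1/\max(q,p_0)}\big).\tag{6.3}$$
By Lemma 2.2(ii),
$$\delta\Sigma=4J\big[\mathcal S(\delta Q,R_*J)+\mathcal S(Q_*,\delta RJ)+\mathcal S(\delta Q,\delta RJ)\big]+O(T^{-c})\tag{6.4}$$
in the norm $\|\cdot\|_*$, and similarly for $\delta\Pi$. In Steps 2–4, the exponents $c$ do not depend on $p$.

By (H3) and (6.3), $\delta Q$ and $\delta R$ have $\mathcal A$ norm at most $T^{c_0/p}$ with values in $\mathfrak S^p$. Put $\eta=T^{-c_0/2p}$. For large $p$, Lemma 2.1(e) shows that $x_\infty\le\eta$, and that the quadratic terms in (6.4) are $O(\eta y_2)$ in $\|\cdot\|_{*,2}$. Together with Lemma 2.2(ii), it also proves (6.1).

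**Step 3.** *The Hilbert–Schmidt norm.* Let
$$e(t)=\sup_{r,s\le t}\big(\|\delta Q(r,s)\|_2+\|\delta R(r,s)\|_2\big).$$
By Lemma 2.2(i), the linear terms of (6.4) at $(t,r)$ are $O(\Delta(t-r)\,e(\max(t,r)))$ in $\|\cdot\|_2$.

In (6.2), replace $R$ and $Q$ by the bounded kernels $\tilde R$ and $\tilde Q$. This costs $K^C\eta y_2$. Substituting the first line of (6.2) in the second, we find
$$e(t)\lesssim\int_0^te(r)\,dr+K^C(\eta y_2+T^{-c}),\qquad x_2\lesssim e(t_*)+\eta y_2+T^{-c}.$$
The constant in front of the integral does not depend on $T$. Gronwall's lemma and (6.3) give $y_2\le K^C(\eta y_2+T^{-c})$. Therefore
$$y_2+x_2+e(t_*)\le T^{-c}.$$

**Step 4.** *Higher Schatten norms.* Choose $p$ so large that the terms $T^{-c}$ above are smaller than $\mathcal N^{-1/p}$. By (6.4), Lemma 2.1(c) and (6.3),
$$x_p\le K^C(y_{\theta p}+T^{-c})\le K^C(x_{\theta p}+\mathcal N^{-1/p}).$$
Interpolating $x_{\theta p}$ between $x_2$ and $x_p$ gives $x_p\le K^C\mathcal N^{-1/p}$. This improves (H3). ∎

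## 7. Estimates on the Dyson series

We show that, as far as the potential is concerned, the Lipschitz constant of $z(s)$ is $O(1)$.

### 7.1. The free model

Write $z(t)-\mu(t)=\sum_if_i(t)\xi_i$, with $\xi_i$ orthonormal in $L^2(\mathbb P)$. Let $l_i$ be the creation operators on the full Fock space $\mathcal F$, and set
$$\mathsf l_t=\sum_iB_t(f_i(t))\otimes l_i,\qquad\mathsf s_t=\mathsf l_t+\mathsf l_t^*.$$
For $Y$ acting on $H$, we have $\mathsf l_t^*Y\mathsf l_r=\mathcal S_{t,r}(Q(t,r),Y)$.

Replacing $B_t(z(t))$ by $\mathsf s_t$ turns a polynomial $w$ in the letters and $J$ into an operator $\mathsf w$ on $H\otimes\mathcal F$. It also turns $U^\zeta$ into a propagator $\mathsf U^\zeta$. The vacuum expectation $\mathsf E\mathsf w$ is an operator on $H$, of norm at most $\|\mathsf w\|$.

**Lemma 7.1.** *If $w$ is a product of $n\le L^{1/2}$ letters and of factors $J$, then*
$$\|\mathbb Ew-\mathsf E\mathsf w\|_{\mathfrak S^{p_0}}\le K^{Cn}.$$

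*Proof.* Let $\Phi_{\psi,\psi'}(Y)=\iint\psi(t)\psi'(r)\mathcal S_{t,r}(Q(t,r),Y)\,dt\,dr$. Semicircular variables satisfy the recursion [NS]
$$\mathsf E[\mathsf S_\psi\mathsf w]=\sum_{w=w'S_{\psi'}w''}\Phi_{\psi,\psi'}(\mathsf E\mathsf w')\,\mathsf E\mathsf w'',$$
where the sum runs over the positions of a letter in $w$.

Apply (2.9) to the first letter of $S_\psi w$. This gives the terms $\mathbb E[\mathcal S(\Gamma_2,w')w'']$, integrated in $t,r,\alpha_2$. By Lemmas 4.2 and 4.3, $\mathbb E$ satisfies the same recursion as $\mathsf E$, up to an error $K^{Cn}$ in $\mathfrak S^{p_0}$. The mean of the first letter is included in this error, since $T^{-1/2}\mathcal N^{1/p_0}\lesssim1$.

By Lemma 2.1(b), $\Phi$ has norm at most $K^C$ on every Schatten class. Induction on $n$ concludes the proof, after increasing $C$. ∎

**Lemma 7.2.** *$\|\mathsf U^\zeta(t,s)\|\lesssim1$ for $|\zeta|\le2$ and $s\le t$.*

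*Proof.* For $F:I\to H\otimes\mathcal F$, Lemma 2.2(i) and (6.1) give
$$\Big\|\int_I\mathsf l_tF(t)\,dt\Big\|^2=\iint\langle F(t),\mathcal S_{t,r}(Q,1)F(r)\rangle\,dt\,dr\lesssim\|F\|_{L^2}^2+T^{-c}\|F\|_{\mathcal A}^2.\tag{7.1}$$
Let $|I|\ge h$, and let $\mathsf W_I^1,\mathsf W_I^2$ be the first two Dyson terms on $I$. By (7.1), $\|\mathbf 1_I\mathsf s\|_*\lesssim|I|^{1/2}$. In particular, $\|\mathsf W^1_I\|\lesssim|I|^{1/2}$.

We claim that $\|\mathsf W_I^2\|\lesssim|I|$. Split $\mathsf s_tJ\mathsf s_r$ into three terms. For $\mathsf l_tJ\mathsf s_r$, apply (7.1) with $F(t)=J\int^t\mathsf s_r\xi\,dr$, where $\xi$ is a unit vector. The term $\mathsf l_t^*J\mathsf l_r^*$ is treated in the same way after taking adjoints. The last term is $\mathsf l_t^*J\mathsf l_r=\mathcal S_{t,r}(Q,J)$, which is covered by Lemma 2.2(i) and (6.1).

We finish as in the theory of rough paths [Ly]. Let
$$\mathsf D_I=\mathsf U_I^\zeta-1-\zeta\mathsf W_I^1-\zeta^2\mathsf W_I^2.$$
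For $|I|=h$, (2.4) gives $\|\mathsf D_I\|\lesssim(Lh^{1/2})^3\ll h$. Suppose that $\|\mathsf D_{I_j}\|\le2|I_j|$ on the two halves $I_1,I_2$ of $I$. Multiplying the two propagators gives
$$\|\mathsf D_I\|\le\|\mathsf D_{I_1}\|+\|\mathsf D_{I_2}\|+C|I|^{3/2}.$$
By dyadic induction, $\|\mathsf D_I\|\le|I|(1+C|I|^{1/2})$ up to a length independent of $T$. On intervals shorter than $h$, the propagator is $1+o(1)$. Composing proves the lemma. ∎

### 7.2. Splitting the gradient

**Proposition 7.3.** *For every $s$, there is a decomposition $\nabla z(s)=X+X'$, with $\|X\|\lesssim1$, which has the following property. Let $|\psi|\le1$, and let $F(t)$ be $1$, or $U(s',s)$ with $s'\ge s$, or $\mathbf 1_{t>s}U(t,s)$. Then*
$$\mathbb E\Big\|\int\psi(t)V_t(F(t)X'g')\,dt\Big\|\le K^{-1}.$$

*Proof.* Let $n=\lfloor L^{1/8}\rfloor$ and $q=\lfloor L^{1/4}\rfloor$. Let $P$ be the Dyson series of $U(s,0)$ cut at order $n$. By (2.4), $P$ is a polynomial in the letters and $J$, and the moduli of its coefficients sum to at most $(CL)^n$.

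Cauchy's inequality in $\zeta$ gives $\|U(s,0)-P\|\le K^C2^{-n}$. Together with Lemma 7.2, it also gives $\|\mathsf P\|\le C_0$ for a constant $C_0$. Define
$$\Gamma=PP^\top/4C_0^2,\qquad X'=\mathbf 1_{\Gamma>1}PA,\qquad X=\nabla z(s)-X'.$$
Then $\|X\|\lesssim1$ and $X'X'^\top\lesssim\Gamma^{2q}$. The free counterpart of $\Gamma$ has norm at most $1/4$.

Cut the Dyson series of $F$ at order $n$ as well. By (2.8), the remainder contributes at most $K^C2^{-n}\ll K^{-1}$. What is left is a sum of terms $e^{i\nu t}w$, where $w$ is a product of at most $n$ letters and of factors $J$. The moduli of the coefficients sum to at most $(CL)^n$. By (2.8),
$$\mathbb E\|B_\psi(wX'g')\|\lesssim\sqrt L\,\big(\mathbb E\|\mathcal S(\Xi,1)\|\big)^{1/2},\qquad\Xi=w\Gamma^{2q}w^*,\quad\mathcal S=\mathcal S_{\psi,\bar\psi}.$$
Since $n\log K\ll q$, it suffices to prove
$$\mathbb E\|\mathcal S(\Xi,1)\|\le K^{Cn}2^{-q}.\tag{7.2}$$

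The polynomials below have degree $O(qn)\ll L^{1/2}$, and $K^{Cqn}=T^{o(1)}$. By Lemma 7.1, $\mathbb E\Xi$ is the sum of an operator of norm at most $K^{Cn}4^{-2q}$ and an operator of $\mathfrak S^{p_0}$ norm $T^{o(1)}$. Lemma 2.1(b) and (e) then give
$$\|\mathcal S(\mathbb E\Xi,1)\|\le K^{Cn}4^{-2q}+T^{-c}.$$
Lemma 7.1 also gives, for $j\le2q$,
$$\mathbb E\|\Gamma^j\|_{p_0}^{p_0}\le4^{-jp_0}+T^{-c}\le2\cdot4^{-jp_0}.\tag{7.3}$$

By Leibniz's rule, $\nabla\Xi$ has the form (4.1), where $X_\alpha$ and $Z_\alpha$ contain factors $\Gamma^j$ and $\Gamma^{j'}$ with $j+j'\ge2q-1$. All other factors contribute at most $K^{Cn}$ in total. Apply (2.6) and (2.8) to $\mathcal S(\Xi,1)$. The two variances in (2.8) are controlled by the second bound in (4.4), so
$$\mathbb E\|\mathcal S(\Xi-\mathbb E\Xi,1)\|\le K^{Cn}\max_{j+j'\ge2q-1}\mathbb E\big[\|\Gamma^j\|_{p_0}\|\Gamma^{j'}\|_{p_0}\big].$$
With (7.3), this proves (7.2). ∎

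## 8. Control of the linearized operator

**Proposition 8.1.** *(H1) holds with $j=1$.*

We first estimate the first two Dyson terms for white noise.

### 8.1. Gaussian estimates

**Lemma 8.2.** *If $|\psi|\le1$ is supported in $I$ and $|I|\ge h$, then $\mathbb E\|B_\psi(g')\|\lesssim\sqrt{\ell|I|}$.*

*Proof.* We may assume that $\psi$ is real, so that $Y=B_\psi(g')$ is symmetric. Let $N_q=(\mathbb E\|Y\|_q^q)^{1/q}$. For even $q$, integration by parts gives
$$\mathbb E\operatorname{tr}Y^q=\sum_{j=0}^{q-2}\mathbb E\operatorname{tr}\big(\mathcal S_{\psi,\psi}(1,Y^j)\,Y^{q-2-j}\big).$$
The sum is symmetric under $j\mapsto q-2-j$. For $j<q/2$, apply Lemma 2.1(c) with exponent $q/j$.

By Lemma 2.1(e), $\|Y\|_{\theta q}$ is $O(T^{-c_0})$-Lipschitz in $g'$. For $q\lesssim L$, its $L^q(\mathbb P)$ norm is thus at most $N_{\theta q}+T^{-c}$. Hölder's inequality yields
$$N_q^2\lesssim|I|\sum_{0\le j<q/2}\Big(|I|^{-2/q}\,\frac{N_{\theta q}+T^{-c}}{N_q}\Big)^j.$$
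Consequently, either $N_q^2\lesssim\ell|I|$, or
$$N_q\le(1-1/\ell)^{-1}|I|^{-2/q}(N_{\theta q}+T^{-c}).$$

Iterate from $q\simeq L$ down to $q\simeq\ell$, rounding $\theta q$ up to an even integer. There are $O(\ell)$ steps. The product of the factors is bounded, because $\log(1/|I|)\le20\ell$. At the last step, (2.8) gives $N_q^2\lesssim\ell|I|$. Since $\|Y\|\lesssim\|Y\|_q$ for $q\simeq L$, the lemma follows. ∎

For $|I|=h$, define the following integrals over $\{r<t\}\subset I^2$:
$$Z_1(f,f')=\iint V_t(f)V_r(f')\,dr\,dt,\qquad Z_2(f,f')=\iint V_t\big(V_r(f)f'\big)\,dr\,dt.$$

**Lemma 8.3.** *$\mathbb E\|Z_j(g',g'')\|\lesssim\ell^2h$ for $j=1,2$.*

*Proof.* On $[-h,h]$, write $\mathbf 1_{s>0}=k_0+k$, where $k_0$ is the Fejér mean of order $L^4$. The Fourier coefficients of $k_0$ have $\ell^1$ norm $O(\ell)$. By Lemma 8.2, and by (2.7) in the case of $Z_2$, the contribution of $k_0$ is $O(\ell\cdot\ell h)$.

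The remainder satisfies $|k|\le1$ and $\|k\|_{L^2}^2\le\|k\|_{L^1}\lesssim h\ell L^{-4}$. For both $Z_1$ and $Z_2$, its contribution is a Gaussian chaos with the four-index kernel
$$\iint k(t-r)\,B_t^\top JB_r\,dr\,dt,$$
up to factors $J$. The flattenings of this kernel are of three types.

- *One index against three.* Lemma 2.1(a) and its dual bound the norm by $Ch^{1/2}\|k\|_{L^2}$.
- *The two indices at $t$ against the two at $r$.* Lemma 2.1(a) and Young's inequality bound the norm by $C\|k\|_{L^1}$.
- *The crossed flattenings* $\iint k(t-r)\mathcal S_{t,r}(J,\cdot)$. Their norm is $\lesssim h\int|k|\Delta$ by Lemma 2.2(i). Their $\mathfrak S^{p_0}$ norm is $O(1)$ by Lemma 2.1(d).

Split $k$ at $|s|=T^{-1/2}$. For the outer part, every flattening has norm at most $h/L$. The iterated Khintchine inequality with exponent $L$ gives $O(h)$.

For the inner part, use the exponent $\ell$. The first two types have $\mathfrak S^\ell$ norm $\lesssim\mathcal N^{2/\ell}T^{-1/4}\ll h$. The crossed ones have $\mathfrak S^\ell$ norm $\lesssim h^{1-p_0/\ell}\lesssim h$. This part contributes $O(\ell h)$. ∎

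### 8.2. Proof of Proposition 8.1

We pass from bounds in expectation to bounds outside a rare event by (4.3). These bounds hold simultaneously for all intervals, modulations and $\zeta$. Indeed, the dependence on the parameters has a polynomial Lipschitz constant, so a polynomial net suffices, and $|\nu|\ge T^N$ is handled by integrating by parts.

**Step 1.** *Reduction to white noise.* Write $z_s=z(s)$, and let $f(t)$ be $z_s$, $z(t)-z_s$ or $z_{s'}-z_s$. Its gradient is $F(t)\nabla z_s$, where $F(t)$ is respectively $1$, $U(t,s)-1$ or $U(s',s)-1$.

Use (H2) for the mean and (2.6) for the fluctuation. Then apply Proposition 7.3, and (2.7) conditionally on $g$. This gives
$$\mathbb E\Big\|\int\psi V_t(f(t))\,dt\Big\|\lesssim\mathbb E\Big\|\int\psi V_t(F(t)g')\,dt\Big\|+K^{-1}.\tag{8.1}$$
Let $I$ start at $s$. Lemma 8.2, (2.7) and (4.2) give, outside a rare event,
$$\|\mathbf 1_IV(z_s)\|_*\lesssim\sqrt{\ell\max(|I|,h)},\qquad\|\mathbf 1_IV(z-z_s)\|_*\le L^4h\ \text{ if }|I|\le h.\tag{8.2}$$
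This proves the first bound of (3.1) with $j=1$.

**Step 2.** *One short interval.* For $I=[s,s']$, set
$$\mathcal D_I=U^\zeta(s',s)-1-\zeta\int_IV_t(z_s)\,dt.$$
Let $|I|=h$. By (2.4), (4.2) and (8.2),
$$\Big\|U^\zeta(\cdot,s)-1-\zeta\int_s^{\,\cdot}V_r(z_s)\,dr\Big\|_{\mathcal A}\lesssim L^6h.\tag{8.3}$$
Inserting this in the equation for $U^\zeta$ gives
$$\mathcal D_I=\zeta\int_IV_t(z(t)-z_s)\,dt+\zeta^2Z_1(z_s,z_s)+O(L^8h^{3/2}).$$
The error is $o(h)$.

By (8.1) and (8.3), the first term is bounded in expectation by $C\,\mathbb E\|Z_2(z_s,g')\|+o(h)$. For the second term, (H2), Lemma 2.2(i) and (6.1) give
$$\|\mathbb EZ_1(z_s,z_s)\|\lesssim h+\Big\|\iint_{r<t}\mathcal S_{t,r}(Q(s,s),J)\Big\|\lesssim h.$$

It remains to treat $Z_2(z_s,g')$ and the fluctuation of $Z_1(z_s,z_s)$. Apply (2.6) to each occurrence of $z_s$ in turn, and split $\nabla z_s=X+X'$. The operator $X$ is removed by (2.7). After expanding the step function in exponentials, the terms containing $X'$ are $O(L/K)$ by Proposition 7.3, and those containing $\mu$ are $O(LT^{-1/2})$. What remains is $Z_j(g',g'')$.

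Lemma 8.3 and (4.3) now give, outside a rare event,
$$\|\mathcal D_I\|\lesssim\ell^2h\qquad(|I|=h).$$

**Step 3.** *Doubling the interval.* Let $|I|=2^jh\le\ell^{-4}$. Let $I_1=[s,s']$ and $I_2$ be the halves of $I$. Then
$$\mathcal D_I=\mathcal D_{I_1}+\mathcal D_{I_2}+(U^\zeta_{I_2}-1)(U^\zeta_{I_1}-1)+\zeta\int_{I_2}V_t(z_{s'}-z_s)\,dt.$$
Suppose that $\|\mathcal D\|\le\sqrt{\ell|I|}$ on both halves, for all $|\zeta|\le2$. By (8.2), $\|U^\zeta-1\|\lesssim\sqrt{\ell|I|}$ on each half. The product is therefore $O(\ell|I|)$. The last term is also $O(\ell|I|)$, by (8.1), (2.7), Lemma 8.2 and (4.3).

Thus each doubling increases the bound on $\|\mathcal D_I\|/|I|$ by $O(\ell)$. There are $O(\ell)$ doublings, so
$$\|\mathcal D_I\|\lesssim\ell^2|I|\ll\sqrt{\ell|I|},$$
which closes the induction.

Hence $\|U_I^\zeta\|\le2$ on all these intervals, and also on those shorter than $h$ by (4.2). Any interval is a union of $O(\ell^4)$ such intervals. Outside a rare event,
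$$\|U^\zeta(t,s)\|\le\exp(C\ell^4)\le K.$$
This is the second bound of (3.1) with $j=1$. ∎

## Appendix A. Bounds on the vertex

We prove Lemma 2.1, using two elementary facts.

First, consider the number of frequencies $|k|\le R_0$ with $|\Phi(k)-\nu|\le1/T$. It is $\lesssim\mathcal N/T$ if $\Phi(k)=\pm|k-k_0|^2$ with $k_0$ bounded, and $\lesssim\mathcal N/\langle Tq\rangle$ if $\Phi(k)=q\cdot k$. This follows by comparison with volumes. If $n_\Phi$ denotes this bound, the large sieve inequality gives
$$\sum_k\Big|\int\psi(t)e^{iTt\Phi(k)}dt\Big|^2\lesssim n_\Phi\|\psi\|_{L^2}^2.\tag{A.1}$$

Second, for $f$ supported in a fixed ball and $|s|\lesssim T$,
$$\Big|(bT)^{-d}\sum_kf(k)e^{ik\cdot x+is|k|^2}\Big|\lesssim\langle s\rangle^{-3/2}\|f\|_{W^{2,\infty}}.\tag{A.2}$$
Indeed, in three of its variables, $f$ is a smooth cutoff times an absolutely convergent Fourier series. For a smooth cutoff, Poisson summation and stationary phase give the bound.

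*Proof of (a) and (b).* Fix the output frequency $k$ of $B_t\Psi$. As a function of $k_1$, the phase $\sigma_1\omega(k_1)+\sigma_2\omega(k-k_1)$ is quadratic if $\sigma_1=\sigma_2$. Otherwise it is linear, with gradient $\pm k$. The dual of (A.1) proves (a), because $Tm(k)^2\lesssim\langle Tk\rangle$. This is an estimate of the type used in [KM].

Part (b) follows from (a) for $p=q=\infty$. The form $\operatorname{tr}(Z^\top\mathcal S(X,Y))$ is symmetric in $X,Y,Z$, so interpolation gives the other cases.

*A decomposition.* Let $\mathcal R=\iint k(t,r)\mathcal S_{t,r}(X,\cdot)\,dt\,dr$, with $|k|\le1$ and $X\in\{1,J\}$. We claim that, for every $\Lambda\ge1$, we can write $\mathcal R=\mathcal R_1+\mathcal R_2$ with
$$\|\mathcal R_2Y\|_2\lesssim\Lambda^{-1}\|Y\|_2,\qquad\|\mathcal R_1Y\|\lesssim\Lambda^C\|Y\|_1,\qquad\|\mathcal R_1\|_{\mathfrak S^2(H\otimes H)}\lesssim\Lambda^C.\tag{A.3}$$
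Denoting by $\circ$ the pointwise product of integral kernels, we have
$$\mathcal S_{t,r}(X,Y)=T\,\iota_t^\top\big[(\iota_tX\iota_r^\top)\circ(\iota_tY\iota_r^\top)\big]\iota_r.\tag{A.4}$$
By (A.2), the region $T|t-r|>\Lambda^2$ contributes an operator of norm $O(1/\Lambda)$ on $H\otimes H$.

The remaining part preserves each diagonal $(Y(k+q,k))_k$ in Fourier variables. On this diagonal, its matrix entries are $O(\Lambda^2/\mathcal N)$. For fixed $t-r$, the phase in $t$ depends on the input frequency through $\pm\omega(k+q)\pm\omega(k)$. By (A.1), the block with index $q$ has Hilbert–Schmidt norm $\lesssim\Lambda^2\langle Tq\rangle^{-1/2}$.

Let $\mathcal R_1$ consist of the $O(\Lambda^{6d})$ blocks with $T|q|\le\Lambda^6$. Since $\sum_k|Y(k+q,k)|\lesssim\mathcal N\|Y\|_1$, we obtain (A.3).

*Proof of (c).* If $\|Y\|\le1$ and $Y$ has rank at most $\delta\mathcal N$, then optimizing $\Lambda$ in (A.3) gives $\|\mathcal RY\|_2\lesssim\delta^{1/2+c}$. Splitting the singular values of a general $Y$ into dyadic blocks gives $\|\mathcal RY\|_2\lesssim\|Y\|_{2\theta}$ for some $\theta<1$.

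The form $\operatorname{tr}(Z^\top\mathcal S(X,Y))$ is a matrix element of $Z\otimes X\otimes Y$ between the tensors $B_\psi$ and $B_{\psi'}$. By Cauchy–Schwarz, its square is at most $\|X\|^2$ times the product of two such forms, with arguments $(|Z|,1,|Y|)$ and $(|Z^*|,1,|Y^*|)$. This proves (c) for $p=2$. Interpolation with (b) gives all $p\ge2$.

*Proof of (d).* By (A.3), the $j$-th singular value of $\mathcal R$ is $\lesssim\Lambda^Cj^{-1/2}+\Lambda^{-1}$ for every $\Lambda$, hence $\lesssim j^{-c}$. This proves (d) for $X\in\{1,J\}$.

For general $X$, expand the $p_0$-th power of the Schatten norm of $\sum X_{ij}B_\psi(e_i)\otimes B_{\psi'}(e_j)$. It equals
$$\sum_{\mathbf i,\mathbf j}(X\otimes\bar X\otimes\cdots)_{\mathbf{ij}}\,\alpha_{\mathbf i}\alpha'_{\mathbf j},\qquad\alpha_{\mathbf i}=\operatorname{tr}\big(B_\psi(e_{i_1})B_\psi(e_{i_2})^*\cdots\big),$$
with $\alpha'$ defined likewise from $\psi'$. This is at most $\|X\|^{p_0}\|\alpha\|_{\ell^2}\|\alpha'\|_{\ell^2}$. Finally, $\|\alpha\|_{\ell^2}^2$ is the same quantity for $X=1$ and $\psi'=\bar\psi$.

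*Proof of (e) and (f).* Testing (A.3) on rank-one operators gives
$$\|B_\psi(f)\|^2\lesssim(\Lambda^{-1}+\Lambda^C/\mathcal N)\|f\|^2.$$
This is the first bound in (e). The second follows for $p=1$ from $\mathcal S(f\otimes f',Y)=B_\psi(f)YB_{\psi'}(f')$, and for all $p$ by interpolation with (b).

For (f), interpolate between
$$\|\mathcal S(\Psi,Y)\|_{2/\theta}\lesssim\|\Psi\|_2\|Y\|\qquad\text{and}\qquad\|\mathcal S(\Psi,Y)\|_1\lesssim\|\Psi\|_2\|Y\|_2.$$
For large $p_0$, this gives $\|\mathcal S(\Psi,Y)\|_r\lesssim\|\Psi\|_2\|Y\|_{p_0}$ with a fixed $r>2$. Hölder's inequality concludes the proof. ∎

## Appendix B. The kinetic kernels

We prove Lemma 2.2.

**Step 1.** *Regularity of $\rho$.* Write $\mathcal C[\rho]=2(\operatorname{Re}\varsigma)\rho+\varpi$, where $\varpi$ is the part containing $\rho_1\rho_2$, and
$$\varsigma=-4m^2\sum_{\sigma_1,\sigma_2}\sigma_2\int\delta(v-\sigma_1v_1-\sigma_2v_2)\,m_1^2m_2^2\,\rho_1\,\frac{i}{\Omega+i0}\,dv_1dv_2.$$
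Let $\mathsf d(v)=\min(1,\operatorname{dist}(v,\mathcal Z))$. For $f$ with bounded support, we claim that
$$\Big|\partial_v^\alpha\Big(m^2\int\frac{f(v,v_1)\,dv_1}{\Omega+i0}\Big)\Big|\lesssim\mathsf d^{2-|\alpha|}\|f\|_{C^{|\alpha|+1}},\qquad|\alpha|\le3,\tag{B.1}$$
and that the norm of $f$ in $C^{|\alpha|}$ suffices if $(\Omega+i0)^{-1}$ is replaced by $\delta(\Omega)$.

If $\sigma_1=\sigma_2$, a translation gives $\Omega=\varrho(v)\mp|v_1|^2$, where $|\partial^\alpha\varrho|\lesssim|\varrho|\,\mathsf d^{-|\alpha|}$. Since $d\ge3$, the integral is bounded. By scaling, $\varrho\partial_\varrho$ acts on it as a first-order operator on $f$. Each derivative in $v$ therefore costs $1/\mathsf d$, while $m^2$ vanishes to second order on $\mathcal Z$.

If $\sigma_1\ne\sigma_2$, then $\Omega$ is linear in $v_1$, with gradient of length $|v|$. A rotation and a translation bound the derivatives of the integral by $|v|^{-1-|\alpha|}$, while $m^2=O(|v|^4)$. This proves the claim.

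Differentiate (KWE). At each order, the equation is linear in the highest derivatives. Gronwall's lemma and (B.1) give, on $[0,\tau]$,
$$|\partial_x^{\alpha'}\partial_v^\alpha\rho|\lesssim\mathsf d^{-(|\alpha|-2)_+}\qquad\text{for }|\alpha|\le3\text{ and all }\alpha'.$$
In particular, $m^2\rho$ is $C^3$ in $v$. Thus $\rho,\varsigma,\varpi$ are smooth in $x$, with values in $W_v^{2,\infty}$.

**Step 2.** *The kernels.* From now on, evaluate $\rho,\varsigma,\varpi$ at $(t,x+tv,v)$, and let $G(t,s)=\exp\int_s^t\varsigma$. For $t\ge s$, define
$$R_*(t,s)=\mathrm{Op}(G(t,s)),\qquad Q_*(t,s)=(2\pi)^d\mathrm{Op}(G(t,s)\rho(s)).$$
For $t<s$, set $R_*=0$ and $Q_*=(2\pi)^d\mathrm{Op}(\overline{G(s,t)}\rho(t))$.

Each of these operators is a rapidly convergent sum $\sum_\eta e^{i\eta\cdot x/T}f_\eta(D)$, with $f_\eta\in W^{2,\infty}$. Products, transposes, and conjugation by the free flow therefore follow the symbolic rules, up to $O(1/T)$ in operator norm.

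The second bound in (i) follows from (A.2) and (A.4). For the first, each pair of Fourier modes of $P$ and $P'$ gives a frequency shift composed with a multiplier. With $s=T(t-r)$, this multiplier is $O(T\langle s\rangle^{-3/2})$ if $\sigma_1=\sigma_2$, by (A.2). If $\sigma_1\ne\sigma_2$, two summations by parts bound it by
$$CT|m(k)|\langle sk\rangle^{-2}\lesssim T\langle s\rangle^{-2}.$$
This proves (i).

**Step 3.** *The Markov limit.* By (i), the region $|t-r|>T^{-3/4}$ contributes $O(T^{-1/8})$ to $\int\Sigma_*(t,r)\,dr$ and to $\int\Pi_*(t,r)\,dr$. In the remaining region, freeze the slowly varying symbols at time $t$, and replace the sums by integrals.

Outside boundary layers of width $T^{-3/4}$, the complex-linear parts of these two integrals become
$$\mathrm{Op}(\varsigma(t))\qquad\text{and}\qquad(2\pi)^d\mathrm{Op}(\varpi(t)),$$
up to $O(T^{-c})$. Here we used $\int_0^\infty e^{is\Omega}ds=i/(\Omega+i0)$.

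The antilinear parts carry a factor $m(k)m(k')e^{iTt(\omega(k)+\omega(k'))}$, multiplied by an amplitude with Lipschitz constant $O(T^{1/2})$. Since $|m(k)m(k')|\lesssim\omega(k)+\omega(k')$, integration by parts shows that their integrals against Lipschitz functions of $t$ are $O(T^{-c})$.

Hence $R_*$ solves the integral equation for $\tilde R$ up to $O(T^{-c})$. Gronwall's lemma gives $\sup\|\tilde R-R_*\|\le T^{-c}$. It follows that, for $t\ge s$, the operator $(2\pi)^{-d}\tilde Q(t,s)$ is within $O(T^{-c})$ of the quantization of
$$G(t,0)|a|^2\overline{G(s,0)}+\int_0^sG(t,r)\varpi(r)\overline{G(s,r)}\,dr.$$
By (KWE), this symbol equals $G(t,s)\rho(s)$. Thus $\sup\|\tilde Q-Q_*\|\le T^{-c}$.

**Step 4.** *Regularity in time.* Let $F$ be $Q_*$, $\tilde Q$, $R_*-\mathbf 1_{t>s}$ or $\tilde R-\mathbf 1_{t>s}$. By the defining equations and (i), $F$ is uniformly Lipschitz. Moreover, $\partial_t\partial_sF$ is the sum of a kernel of size $O(1+\Delta(t-s))$ and a bounded multiple of $\delta(t-s)$. Integrating twice gives $\|F\|_{\mathcal A}\lesssim L^2$.

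Let $X$ be $\tilde Q-Q_*$ or $\tilde R-R_*$, and expand it in cosines on $[0,\tau]^2$:
$$X(t,r)=\sum_{j,k}X_{jk}\cos\tfrac{\pi jt}{\tau}\cos\tfrac{\pi kr}{\tau}.$$
On $\ell^2\otimes H$, the matrix $(X_{jk})$ has norm $O(T^{-c})$. By Schur's test for $X$ and its derivatives, $(\langle j\rangle X_{jk}\langle k\rangle)$ has norm $O(1)$. By interpolation,
$$\mathbf X=\big(\langle j\rangle^{3/4}X_{jk}\langle k\rangle^{3/4}\big)$$
has norm $O(T^{-c/4})$.

Set $\psi_j=\langle j\rangle^{-3/4}\cos(\pi jt/\tau)$. By Lemma 2.1(a), the row $\mathbf B_\psi=(B_{\psi\psi_j})_j$ is bounded. For a constant operator $Y$,
$$\iint\psi(t)\psi'(r)\,\mathcal S_{t,r}(X(t,r),Y)\,dt\,dr=\mathbf B_\psi(\mathbf X\otimes Y)\mathbf B_{\psi'}^\top.$$
The same applies to $XJ$. Expanding a general $Y$ in exponentials proves the last assertion of (ii). ∎

## References

[ACG] I. Ampatzoglou, C. Collot, P. Germain, Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting, *Amer. J. Math.* 147 (2025), 1053–1158.

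[AHS] Y. Alama Bronsard, F. Hernández, G. Staffilani, On the wave kinetic dynamics of the Benjamin–Ono equation, arXiv:2612.33464.

[BBH] A. Bandeira, M. Boedihardjo, R. van Handel, Matrix concentration inequalities and free probability, *Invent. Math.* 234 (2023).

[BDH] A. Black, R. Drogin, F. Hernández, Tail bounds for the Dyson series of random Schrödinger equations, arXiv:2502.02566.

[BK] D. Brydges, T. Kennedy, Mayer expansions and the Hamilton–Jacobi equation, *J. Stat. Phys.* 48 (1987).

[Bo] C. Borell, The Brunn–Minkowski inequality in Gauss space, *Invent. Math.* 30 (1975).

[Br] E. Brun, Long time well-posedness and wave turbulence limit for a quadratic non-linear Schrödinger equation with well prepared random initial data, arXiv:2609.28093.

[Ch] S. Chatterjee, Fluctuations of eigenvalues and second order Poincaré inequalities, *Probab. Theory Related Fields* 143 (2009).

[DH1] Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, *Invent. Math.* 233 (2023).

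[DH2] Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.

[Du] M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, *Comm. Math. Phys.* 382 (2021).

[HP] U. Haagerup, G. Pisier, Bounded linear operators between C\*-algebras, *Duke Math. J.* 71 (1993).

[HRST] A. Hannani, M. Rosenzweig, G. Staffilani, M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation – Generalization for the inhomogeneous kinetic limit, arXiv:2210.17445.

[HSZ] Z. Hani, J. Shatah, H. Zhu, Inhomogeneous turbulence for the Wick nonlinear Schrödinger equation, arXiv:2309.12037.

[HT] U. Haagerup, S. Thorbjørnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group, *Ann. of Math.* 162 (2005).

[KM] S. Klainerman, M. Machedon, On the uniqueness of solutions to the Gross–Pitaevskii hierarchy, *Comm. Math. Phys.* 279 (2008).

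[Kr] R. Kraichnan, The structure of isotropic turbulence at very high Reynolds numbers, *J. Fluid Mech.* 5 (1959).

[LP] F. Lust-Piquard, G. Pisier, Non commutative Khintchine and Paley inequalities, *Ark. Mat.* 29 (1991).

[LS] J. Lukkarinen, H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, *Invent. Math.* 183 (2011).

[Ly] T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998).

[Ma] X. Ma, Almost sharp wave kinetic theory of multidimensional KdV type equations with $d\ge3$, arXiv:2204.06148.

[NS] A. Nica, R. Speicher, *Lectures on the Combinatorics of Free Probability*, Cambridge University Press, 2006.

[Pi] G. Pisier, Probabilistic methods in the geometry of Banach spaces, *Lecture Notes in Math.* 1206 (1986).

[ST] G. Staffilani, M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation, arXiv:2106.09819.

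[Tr] J. Tropp, Second-order matrix concentration inequalities, *Appl. Comput. Harmon. Anal.* 44 (2018).
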